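\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\Dom}{{\rm Dom}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\wto}{\rightharpoonup}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title[Stability of Hodge eigenvalues]{Stability of Hodge eigenvalues under a lower Ricci curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the eigenvalues of the Hodge Laplacian on closed $n$-manifolds with Ricci curvature bounded below. Their Gromov--Hausdorff continuity is known for functions and one-forms, and in higher degrees under a lower bound on the sectional curvature. We first show that the Ricci bound suffices in every degree, and that the continuity is uniform along the spectrum: near a given closed $n$-manifold, all eigenvalues change by a factor close to $1$. In particular, pinching the first $n$ nonzero eigenvalues on functions under $\Ric\ge n-1$ pinches the whole Hodge spectrum. We then prove the same stability, with uniform constants, for linearly locally contractible manifolds. Finally, we identify the limits of their eigenvalues with the spectrum of a Hodge Laplacian on the limit space, which may be singular.
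\end{abstract}

\maketitle

\section{introduction}

The Hodge Laplacian of a closed connected Riemannian manifold $(M^n,g)$, $n\ge2$, is the operator
\begin{align}
\Delta:=dd^*+d^*d
\end{align}
on differential forms. We list its eigenvalues on $p$-forms, with multiplicity, as
\begin{align*}
0\le\lambda_{p,1}(M)\le\lambda_{p,2}(M)\le\cdots.
\end{align*}
The number of zeros in this list is the Betti number $b_p(M)$.

For functions, a lower Ricci bound makes the spectrum stable. Cheeger and Colding \cite{CC00} proved Fukaya's conjecture \cite{Fu87} that $\lambda_{0,k}$ is continuous under measured Gromov--Hausdorff convergence with such a bound. In the other direction, Petersen \cite{Pet99} and Aubry \cite{Au05} showed that a manifold with $\Ric\ge n-1$ is Gromov--Hausdorff close to the unit sphere if its $n^{\text{th}}$ nonzero eigenvalue on functions is close to $n$.

It is natural to ask whether Fukaya's conjecture extends to forms. Collapsing has to be excluded, since it can create small eigenvalues \cite{CoCo90}. Dodziuk \cite{Do82} showed that a small bi-Lipschitz change of the metric multiplies every $\lambda_{p,k}$ by a factor close to $1$. Honda \cite{Ho17} proved spectral convergence on one-forms for noncollapsed sequences with two-sided Ricci bounds. One-forms under a lower Ricci bound were treated recently: see \cite{OneForm} for convergence and \cite{Poinc} for a uniform spectral gap. For forms of all degrees, Lott \cite[Remark 4.42]{Lo18} asked whether the eigenvalues converge under a lower bound on the sectional curvature. This was answered affirmatively in \cite{BiLip} and \cite{Sec}; see also \cite{Alex}.

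To our knowledge, the case of general degree under a lower Ricci bound has remained open, even when the limit is smooth. For $2\le p\le n-2$ the Bochner formula contains the Weyl tensor, so it gives no estimate for an eigenform. Dodziuk's theorem does not apply either, because the homeomorphisms of \cite{CC97} come with bi-H\"older bounds only.

Our first main result is that Dodziuk's conclusion holds nevertheless:

\begin{theorem}\label{thm1}
Let $M^n$ be a closed Riemannian manifold. For any $\kappa\ge0$ and $\epsilon>0$ there exists $\delta=\delta(M,\kappa,\epsilon)>0$ with the following property. If $M'$ is a closed $n$-manifold with $\Ric\ge-\kappa$ and $d_{\rm GH}(M,M')<\delta$, then
\begin{align}\label{main}
e^{-\epsilon}\lambda_{p,k}(M)\le\lambda_{p,k}(M')\le e^{\epsilon}\lambda_{p,k}(M)\quad\text{for all }0\le p\le n\text{ and all }k\ge1.
\end{align}
\end{theorem}

\begin{remark}
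The constant $\delta$ does not depend on $k$. Thus \eqref{main} is stronger than the continuity of each eigenvalue.
\end{remark}

Together with the theorem of Petersen and Aubry, this gives:

\begin{corollary}\label{cor}
For any $\epsilon>0$ there exists $\delta=\delta(n,\epsilon)>0$ such that, if a closed $n$-manifold $M'$ has $\Ric\ge n-1$ and its $n^{\text{th}}$ nonzero eigenvalue on functions is at most $n+\delta$, then \eqref{main} holds with $M=\mathbb{S}^n$.
\end{corollary}

\begin{remark}
In particular $\lambda_{p,1}(M')\ge e^{-\epsilon}p(n-p+1)$ for $1\le p\le n/2$. Up to the factor $e^{-\epsilon}$, this is the bound that Gallot and Meyer \cite{GM75} proved when the curvature operator is at least $1$.
\end{remark}

We can allow singular limits if we add a topological condition. Let $\Lambda\ge2$. We say that $M$ is \emph{$\Lambda$-contractible up to scale $r_0$} if the inclusion $B_r(x)\to B_{\Lambda r}(x)$ is null-homotopic for all $x\in M$ and $0<r\le r_0$. Our second main result is:

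\begin{theorem}\label{thm2}
For any $\Lambda\ge2$ and $r_0,D_0,\epsilon>0$ there exists $\delta=\delta(n,\Lambda,r_0,D_0,\epsilon)>0$ with the following property. Let $M,M'$ be closed $n$-manifolds with $\Ric\ge-(n-1)$ and diameter at most $D_0$, both $\Lambda$-contractible up to scale $r_0$. If $d_{\rm GH}(M,M')<\delta$, then \eqref{main} holds.
\end{theorem}

\begin{remark}
By Grove and Petersen \cite{GP88}, lower bounds on the sectional curvature and the volume and an upper bound on the diameter give such $\Lambda$ and $r_0$. Hence Theorem \ref{thm2} contains the continuity of eigenvalues asked for by Lott, and makes it uniform in $k$.
\end{remark}

\begin{remark}
For $n\ge4$ the topological condition cannot be replaced by a lower volume bound. Perelman \cite{Pe97} constructed four-manifolds with $\Ric>0$, bounded diameter, volume bounded below and $b_2\to\infty$. Their products with a flat torus $T^{n-4}$ have a Gromov--Hausdorff convergent subsequence, along which $b_p\to\infty$ for all $2\le p\le n-2$. For $n\ge5$ a fixed positive eigenvalue also has unbounded multiplicity, so discarding the harmonic forms does not help.
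\end{remark}

Finally, we identify the limit. On a noncollapsed limit space $X$, let $d_X$ be the $L^2$-closure of the exterior derivative on sums of forms $f_0\,df_1\wedge\cdots\wedge df_p$ with Lipschitz $f_j$, and let $\Delta_X=(d_X+d_X^*)^2$. Section \ref{sec4} shows that this is well defined.

\begin{theorem}\label{thm3}
Let $M_i$ be closed $n$-manifolds with $\Ric\ge-(n-1)$ which are $\Lambda$-contractible up to scale $r_0$ and converge to a compact space $X$ in the Gromov--Hausdorff sense. Then the sequence is noncollapsed, $\Delta_X$ has discrete spectrum, and
\begin{align*}
\lim_{i\to\infty}\lambda_{p,k}(M_i)=\lambda_{p,k}(X)\quad\text{for all }p,k.
\end{align*}
For large $i$, the kernel of $\Delta_X$ on $p$-forms has dimension $b_p(M_i)$.
\end{theorem}

We prove Theorem \ref{thm3} first. The Bochner formula is used only for functions. For forms it is replaced by a homotopy formula, whose kernel is built from Whitney forms by Poincar\'e duality. The discretization goes back to Weil \cite{We52} and Whitney \cite{Wh57}, and Dodziuk and Patodi \cite{DP76} used it to approximate the Hodge spectrum of a fixed manifold. The idea that linear local contractibility of a manifold yields analytic estimates is due to Semmes \cite{Se96}, who proved Poincar\'e inequalities for functions in this way. Theorems \ref{thm1} and \ref{thm2} then follow from Theorem \ref{thm3} and a Weyl law which is uniform along the sequence.

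\textbf{Organization:} Section \ref{sec2} collects known facts on Ricci limit spaces and Whitney forms. Section \ref{sec3} proves the homotopy formula and the estimates that follow from it. Section \ref{sec4} proves Theorem \ref{thm3}, and Section \ref{sec5} proves Theorems \ref{thm1} and \ref{thm2}.

\section{preliminary results}\label{sec2}

Manifolds are connected and balls are open. We write $v_n$ for the volume of the Euclidean unit ball, $\|\cdot\|$ for the $L^2$ norm, and $D=d+d^*$, so that $\|D\omega\|^2=\|d\omega\|^2+\|d^*\omega\|^2$. Forms are complexified when resolvents are used.

Let $\cM(n,\Lambda)$ be the class of closed $n$-manifolds with $\Ric\ge-(n-1)$ which are $\Lambda$-contractible up to scale $1$. It is preserved when the metric is multiplied by a constant greater than $1$. After such a rescaling, the manifolds in Theorems \ref{thm2} and \ref{thm3} belong to it.

We use the following consequence of the Bishop--Gromov theorem without further comment.

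\begin{lemma}[Volume comparison]
Let $M^n$ be complete with $\Ric\ge-(n-1)$, and let $0<r\le R\le R_0$. Then $\Vol(B_R(x))\le C(n,R_0)R^n$, and an $r$-separated subset of $B_R(x)$ has at most $C(n,R_0)(R/r)^n$ points.
\end{lemma}

A convergent sequence $(M_i,x_i)\to(X,x)$ is always realized in a common proper metric space $Z$. It is \emph{noncollapsed} if $\inf_i\Vol(B_1(x_i))>0$.

\begin{lemma}[Volume convergence, \cite{Co97}, \cite{CC97}]\label{volconv}
Let $(M_i^n,x_i)\to(X,x)$, where the $M_i$ are complete with $\Ric\ge-(n-1)$. If $X$ is a smooth $n$-manifold, the sequence is noncollapsed. If the sequence is noncollapsed, then:
\begin{enumerate}
\item the volume measures converge weakly to $\cH^n$;
\item $\cH^n$-almost every $y\in X$ is regular, that is, $\cH^n(B_r(y))/(v_nr^n)\to1$ as $r\to0$;
\item if $\Ric_{M_i}\ge-\kappa_i$ with $\kappa_i\to0$, and $\Vol(B_R(x_i))\to v_nR^n$ for every $R$, then $X=\R^n$.
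\end{enumerate}
\end{lemma}

\begin{lemma}[Local contractibility, {\cite{Pe94}, \cite[Appendix 1]{CC97}}]\label{perelman}
There exists $\eta=\eta(n)>0$ such that, if $M^n$ is complete, $\Ric\ge-\eta t^{-2}$ and $\Vol(B_t(x))\ge(1-\eta)v_nt^n$, then $B_{t/16}(x)$ is contractible in $B_{t/8}(x)$.
\end{lemma}

A noncollapsed limit $X$ has a measurable Euclidean cotangent bundle of rank $n$. It is generated by the differentials of Lipschitz functions, which obey the usual rules of calculus \cite{Ch99}, \cite{CC00}. We say that functions $f_i$ on $M_i$ \emph{converge in energy} to $f$ if they are uniformly Lipschitz, converge to $f$ locally uniformly, and satisfy $\int\zeta|df_i|^2\to\int\zeta|df|^2$ for all $\zeta\in C_c(Z)$.

\begin{lemma}[Convergence of functions, \cite{Ho11}, \cite{Ho15}, \cite{GMS15}, \cite{AH17}]\label{functions}
Along a noncollapsed sequence as in Lemma \ref{volconv}, the following hold.
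\begin{enumerate}
\item If $f_i^1,\dots,f_i^m$ converge in energy, $\Phi$ is continuous and $\zeta\in C_c(Z)$, then
\begin{align*}
\int_{M_i}\zeta\,\Phi\big((f_i^a)_a,(\langle df_i^a,df_i^b\rangle)_{a,b}\big)\longrightarrow\int_X\zeta\,\Phi\big((f^a)_a,(\langle df^a,df^b\rangle)_{a,b}\big).
\end{align*}
In particular, smooth Lipschitz functions of $f_i^1,\dots,f_i^m$ converge in energy.
\item If $y_i\to y$, then $d(y_i,\cdot)\to d(y,\cdot)$ in energy.
\item Every compactly supported Lipschitz function $f$ on $X$ is the limit in energy of functions $f_i$ with uniformly bounded supports. For $t>0$, the heat flows $e^{-t\Delta}f_i$ converge in energy to $e^{-t\Delta}f$. As $t\to0$, the functions $e^{-t\Delta}f$ stay uniformly Lipschitz and tend to $f$ in $W^{1,2}$.
\end{enumerate}
\end{lemma}

Next we recall Whitney forms. Cochains are real and alternating, $\partial$ is the simplicial boundary and $\partial^*$ is the coboundary. Let $\phi=\{\phi_a\}_{a\in A}$ be a finite Lipschitz partition of unity on a closed manifold $M$. Its nerve $K(\phi)$ consists of the subsets of $A$ for which the supports of the $\phi_a$ have a common point. For a $q$-cochain $c$ on the nerve, put
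\begin{align}
W_\phi c=\sum_{a_0,\dots,a_q}c(a_0,\dots,a_q)\,\phi_{a_0}\,d\phi_{a_1}\wedge\cdots\wedge d\phi_{a_q}.
\end{align}
Given a second partition $\phi'$, let $K(\phi,\phi')$ be the nerve of the disjoint union of the two families. The functions $(1-t)\phi_a$ and $t\phi'_b$ form a partition $\tilde\phi$ on $M\times[0,1]$. For a cochain $c$ on $K(\phi,\phi')$, put
\begin{align}
P_{\phi,\phi'}c=\int_0^1\iota_{\partial_t}W_{\tilde\phi}c\,dt.
\end{align}

Fix a smooth $\psi:[0,\infty)\to[0,1]$ which equals $1$ on $[0,1]$ and has support in $[0,2)$. A \emph{standard partition of scale $r\le1$} is given by a maximal $r$-separated set $A\subset M$ and
\begin{align*}
\phi_a=\frac{\psi(d(a,\cdot)/r)}{\sum_{b\in A}\psi(d(b,\cdot)/r)}.
\end{align*}
The denominator is at least $1$. If $\Ric\ge-(n-1)$, then $|d\phi_a|\le C(n)/r$, and each support meets at most $C(n)$ others.

\begin{lemma}[Whitney forms, \cite{Wh57}]\label{whitney}
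In the sense of distributions,
\begin{align}\label{Wid}
dW_\phi=W_\phi\partial^*,\qquad W_{\phi'}-W_\phi=dP_{\phi,\phi'}+P_{\phi,\phi'}\partial^*.
\end{align}
If $\phi$ consists of the barycentric coordinates of a triangulation, then $\int_\tau W_\phi c=c(\tau)$ for each $q$-simplex $\tau$. If $\Ric\ge-(n-1)$ and $\phi,\phi'$ are standard with scales in $[r/2,r]$, then at almost every $x$,
\begin{align}\label{Wbd}
|W_\phi c|\le C(n)r^{-q}|c|_x,\qquad|P_{\phi,\phi'}c|\le C(n)r^{1-q}|c|_x,
\end{align}
where $|c|_x$ is the maximum of $|c|$ over the simplices all of whose supports contain $x$.
\end{lemma}

\begin{proof}
The first identity follows from $\sum\phi_a=1$ and $\sum d\phi_a=0$. The second is the usual homotopy formula for $W_{\tilde\phi}c$, which is polynomial in $t$. On a simplex $\tau=(a_0,\dots,a_q)$ of a triangulation, $W_\phi c=q!\,c(\tau)\,d\phi_{a_1}\wedge\cdots\wedge d\phi_{a_q}$, which has integral $c(\tau)$. Finally, each term of $W_\phi c$ contains $q$ differentials on $M$, and each term of $P_{\phi,\phi'}c$ contains $q-1$.
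\end{proof}

\section{estimate of differential forms}\label{sec3}

In this section $M\in\cM(n,\Lambda)$, and constants depend only on $n$ and $\Lambda$ unless we indicate otherwise. The main lemma writes any form as a Whitney form, plus a small form, plus the differential of a small form.

\begin{lemma}\label{homotopy}
There exist $r_1,C>0$ with the following property. For every standard partition $\phi$ of scale $r\le r_1$, there are linear maps $I$ from $L^2$ $p$-forms to $p$-cochains on $K(\phi)$, and $h$ from $L^2$ $p$-forms to $L^2$ $(p-1)$-forms, such that, with $S=W_\phi I$:
\begin{enumerate}
\item $I1=1$, and $|I\omega(\sigma)|\le Cr^{p-n}\int_{B_{Cr}(a)}|\omega|$ for every vertex $a$ of $\sigma$;
\item $\|S\omega\|\le C\|\omega\|$ and $\|h\omega\|\le Cr\|\omega\|$;
\item for $\omega\in W^{1,2}$ we have $Id\omega=\partial^*I\omega$ and, in the sense of distributions,
\begin{align}\label{hf}
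\omega=S\omega+dh\omega+hd\omega.
\end{align}
\end{enumerate}
\end{lemma}

Integration over a $p$-simplex is not bounded on $L^2$. We replace it by integration against a bounded $(n-p)$-form, and we first construct these forms as cochains.

Let $\mathcal R(s)$ be the simplicial complex of finite subsets of $M$ with diameter less than $s$, and let $C^q(s)$ be its space of $q$-cochains, with $C^{-1}(s)=0$. We restrict cochains to smaller $s$ without changing the notation. A cochain is \emph{supported in $U$} if it vanishes on every simplex with a vertex outside $U$. We fix a total order on the points of $M$, so that a cochain is determined by its values on increasing tuples.

Every ball of radius $1$ is orientable, since its loops are null-homotopic in $M$. If $M$ is not orientable, the cochains in $C^q(s)$ take values in the orientation line bundle, whose fibres at nearby points are identified along short paths. Their Whitney forms are twisted in the same way, so the integrals below make sense. Each calculation takes place in one ball of radius $1$, where the bundle is trivial, and we omit it from the notation.

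A cocycle $c\in C^q(s)$ defines a singular cocycle $\hat c$ on the singular simplices of diameter less than $s$, by evaluation at the vertices. By subdivision, these simplices suffice to compute cohomology. If $q=n$ and $c$ is supported in a ball of radius $1/2$, we define
\begin{align}\label{deg}
\deg c=\sum_\tau c(\tau),
\end{align}
where $\tau$ runs over the positively oriented $n$-simplices of a fine triangulation. This is the value of $\hat c$ on the fundamental class. It does not depend on the triangulation, and it vanishes on the coboundary of a cochain supported in the same ball.

Put $\theta=\frac18(2\Lambda)^{-n-1}$.

\begin{lemma}\label{straight}
Let $s\le1$, and let $T$ be a triangulation of mesh less than $\theta s$. To every simplex $\sigma$ of $\mathcal R(2\theta s)$ of dimension at most $n+1$ one can assign a singular simplex $\Sigma\sigma$ with the same ordered vertices and diameter less than $s$, compatibly with faces, so that the simplices of $T$ are assigned to themselves.
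\end{lemma}

\begin{proof}
We arrange by induction on $q$ that $\Sigma(x_0,\dots,x_q)$ lies in the ball about $x_0$ of radius $(2\Lambda)^q2\theta s$. This holds for vertices and for the simplices of $T$. For any other $q$-simplex, the faces already constructed give a map of its boundary into the ball about $x_0$ of radius $2(2\Lambda)^{q-1}2\theta s\le1$. By $\Lambda$-contractibility this map extends over the simplex as required. Finally, $(2\Lambda)^{n+1}2\theta s=s/4$.
\end{proof}

Given $s$, choose a maximal $(\theta s/2)$-separated set $A\subset M$ and a map $\pi:M\to A$ which moves points by less than $\theta s/2$. Let $\mathcal R_A$ be the subcomplex of $\mathcal R(2\theta s)$ spanned by $A$. Then $\pi$ is a simplicial map $\mathcal R(\theta s)\to\mathcal R_A$. For a cocycle $c\in C^q(2\theta s)$, the prism identity gives, on $\mathcal R(\theta s)$,
\begin{align}\label{prism}
c-\pi^*c=\partial^*Hc,\qquad Hc(x_0,\dots,x_{q-1})=\sum_j(-1)^jc(\pi x_0,\dots,\pi x_j,x_j,\dots,x_{q-1}),
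\end{align}
where $x_0<\dots<x_{q-1}$.

\begin{lemma}\label{primitive}
Let $0<s\le R\le1/(10\Lambda)$, and let $c\in C^q(s)$ be a bounded cocycle supported in $B_R(x)$. Suppose that $q<n$, or that $q=n$ and $\deg c=0$. Then $c=\partial^*b$ on $\mathcal R(\theta s)$ for some $b\in C^{q-1}(\theta s)$ supported in $B_{4\Lambda R}(x)$, with
\begin{align*}
\sup|b|\le C(n,\Lambda,R/s)\sup|c|.
\end{align*}
\end{lemma}

\begin{proof}
All balls in this proof are centered at $x$. The natural map from $H^q(M,M\setminus\overline{B_R})$ to $H^q(M,M\setminus\overline{B_{2\Lambda R}})$ factors through
\begin{align*}
H_c^q(B_{2R})\longrightarrow H^q_c(B_{2\Lambda R}).
\end{align*}
By Poincar\'e duality this is the map $H_{n-q}(B_{2R})\to H_{n-q}(B_{2\Lambda R})$, which is zero for $q<n$. For $q=n$, the class of $\hat c$ in $H^n_c(B_{2R})=\R$ is $\deg c=0$. In either case $\hat c=\partial^*b_0$, where $b_0$ vanishes on the singular simplices that miss $\overline{B_{2\Lambda R}}$. If $q=0$, this says that $c=0$. Otherwise $b_1=b_0\circ\Sigma$ is supported in $B_{3\Lambda R}$ and satisfies $\partial^*b_1=c$ on $\mathcal R(2\theta s)$.

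To obtain a bounded solution, consider the equation $\partial^*b_2=c$ on $\mathcal R_A$, for $b_2$ supported in $B_{3\Lambda R}$. It involves only the points of $A\cap B_{4\Lambda R}$, whose number is at most $C(n,\Lambda,R/s)$. Thus it is a linear system of bounded size with coefficients $0,\pm1$, and it is solved by $b_1$. There are only finitely many such matrices, so there is a solution with $\sup|b_2|\le C(n,\Lambda,R/s)\sup|c|$. By \eqref{prism}, $b=\pi^*b_2+Hc$ has the required properties.
\end{proof}

\begin{lemma}\label{generator}
For $x\in M$ and $s\le1/(10\Lambda)$ there is a cocycle $c\in C^n(\theta s)$ supported in $B_{2s}(x)$ with $\deg c=1$ and $\sup|c|\le C$.
\end{lemma}

\begin{proof}
Let $z$ be a singular cocycle representing the generator of $H^n(M,M\setminus\{x\})$. Then $c_1=z\circ\Sigma\in C^n(2\theta s)$ is a cocycle supported in $B_s(x)$. Since $\Sigma$ fixes the simplices of $T$, we have $\deg c_1=1$. By \eqref{prism}, also $\deg\pi^*c_1=1$.

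Let $V$ be the space of $n$-cocycles on $\mathcal R_A$ supported in $B_s(x)$. It is the kernel of a matrix of bounded size with entries $0,\pm1$, so it is spanned by integer cocycles bounded by $C$. We have shown that the linear function $v\mapsto\deg\pi^*v$ is not zero on $V$. Hence it is nonzero on one of these integer cocycles $v$. By \eqref{deg}, $\deg\pi^*v$ is an integer, so $c=\pi^*v/\deg\pi^*v$ is bounded by $C$.
\end{proof}

\begin{lemma}\label{integral}
Let $s\le1/4$, let $c\in C^n(s)$ be a cocycle supported in a ball of radius $1/2$, and let $\chi$ be a standard partition of scale at most $s/4$. Then $\int_MW_\chi c=\deg c$.
\end{lemma}

\begin{proof}
Let $\chi'$ be the barycentric coordinates of a smooth triangulation of mesh less than $s/4$. The vertex set of each simplex of $K(\chi,\chi')$ has diameter less than $s$, so $c$ defines a cocycle on this complex. By Lemma \ref{whitney} and Stokes' theorem, $\int W_\chi c=\int W_{\chi'}c=\sum_\tau c(\tau)$.
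\end{proof}

Now we can prove Lemma \ref{homotopy}.

\begin{proof}[Proof of Lemma \ref{homotopy}]
Let $\rho_j=2^{-j}r$. Choose standard partitions $\phi^j$ of scale $\rho_j$, with $\phi^0=\phi$ and with index sets regarded as disjoint. Let $K_j=K(\phi^j,\phi^{j+1})$ and $K=\bigcup_{j\ge0}K_j$. For a simplex $\sigma$ of $K$, let $\rho_\sigma$ be the largest scale of its vertices. The vertices of $\sigma$ are within $4\rho_\sigma$ of each other, and its faces have scale $\rho_\sigma$ or $\rho_\sigma/2$.

\textbf{Step A: dual cochains.} We find constants $L_0\le\dots\le L_{n+1}=:L$ and, for each oriented $p$-simplex $\sigma$ of $K$ with $p\le n+1$, a cochain $c_\sigma\in C^{n-p}(\rho_\sigma/L_p)$. It is bounded by $L_p$, is supported in $B_{L_p\rho_\sigma}(a)$ for each vertex $a$ of $\sigma$, and satisfies
\begin{align}\label{dual}
\partial^*c_\sigma=(-1)^pc_{\partial\sigma}\quad(p\ge1),\qquad\partial^*c_\sigma=0,\ \deg c_\sigma=1\quad(p=0).
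\end{align}
Here $\sigma\mapsto c_\sigma$ is extended linearly to chains.

For $p=0$, use Lemma \ref{generator}. Let $p\ge1$, and assume the construction is done in lower dimensions. Then $c_{\partial\sigma}$ is a cocycle of dimension $n-p+1$ by \eqref{dual}, and its degree is zero if $p=1$. Apply Lemma \ref{primitive} with
\begin{align*}
s=\rho_\sigma/(2L_{p-1}),\qquad R=(L_{p-1}+4)\rho_\sigma.
\end{align*}
This gives $c_\sigma$ and a constant $L_p$ depending only on $n,\Lambda,L_{p-1}$. For $p=n+1$ it gives $c_\sigma=0$ and $c_{\partial\sigma}=0$. The induction has $n+1$ steps, so all the radii are admissible if $r\le r_1(n,\Lambda)$.

\textbf{Step B: the operators at one scale.} Let $\chi^j$ be a standard partition of scale $\rho_j/(8L)$. For a $p$-form $\omega$ and a $p$-simplex $\sigma$ of $K_j$, define
\begin{align*}
I_j\omega(\sigma)=\int_M\omega\wedge W_{\chi^j}c_\sigma,\qquad S_j=W_{\phi^j}I_j.
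\end{align*}
By Lemma \ref{integral}, $I_j1=1$, and hence $S_j1=1$. If $\omega$ is smooth and $\sigma$ is a $(p+1)$-simplex, then Stokes' theorem, \eqref{Wid} and \eqref{dual} give
\begin{align*}
I_jd\omega(\sigma)=(-1)^{p+1}\int_M\omega\wedge W_{\chi^j}\partial^*c_\sigma=I_j\omega(\partial\sigma).
\end{align*}
Thus $I_jd=\partial^*I_j$ and $S_jd=dS_j$. By \eqref{Wbd}, $|W_{\chi^j}c_\sigma|\le C\rho_j^{p-n}$ for a $p$-simplex $\sigma$. This proves (1) for $I=I_0$. Using \eqref{Wbd} again, we have at almost every $x$, for all $\omega$,
\begin{align}\label{Sbd}
|S_j\omega|(x)\le C\rho_j^{-n}\int_{B_{C\rho_j}(x)}|\omega|.
\end{align}

\textbf{Step C: consecutive scales.} For a $p$-form $\omega$ and a $(p-1)$-simplex $\tau$ of $K(\phi^{j+1})$, define
\begin{align*}
Q_j\omega(\tau)=(-1)^p\int_M\omega\wedge P_{\chi^j,\chi^{j+1}}c_\tau.
\end{align*}
Let $\omega$ be smooth, let $\sigma$ be a $p$-simplex of $K(\phi^{j+1})$, and write $P=P_{\chi^j,\chi^{j+1}}$. Then
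\begin{align*}
(I_{j+1}-I_j)\omega(\sigma)&=\int_M\omega\wedge dPc_\sigma+\int_M\omega\wedge P\partial^*c_\sigma\\
&=(-1)^{p+1}\int_Md\omega\wedge Pc_\sigma+(-1)^p\int_M\omega\wedge Pc_{\partial\sigma}\\
&=Q_jd\omega(\sigma)+\partial^*Q_j\omega(\sigma).
\end{align*}
Since $S_{j+1}-S_j=W_{\phi^{j+1}}(I_{j+1}-I_j)+(W_{\phi^{j+1}}-W_{\phi^j})I_j$, it follows from \eqref{Wid} that
\begin{align}\label{step}
S_{j+1}-S_j=dh_j+h_jd,\qquad h_j:=W_{\phi^{j+1}}Q_j+P_{\phi^j,\phi^{j+1}}I_j.
\end{align}
By \eqref{Wbd}, $Q_j\omega$ satisfies the same bound as $I_j\omega$. The outer operators in $h_j$ contribute a factor $C\rho_j^{1-p}$. Therefore
\begin{align}\label{hbd}
|h_j\omega|(x)\le C\rho_j^{1-n}\int_{B_{C\rho_j}(x)}|\omega|.
\end{align}
The balls in \eqref{Sbd} and \eqref{hbd} have volume at most $C\rho_j^n$. The Cauchy--Schwarz inequality and Fubini's theorem then give $\|S_j\omega\|\le C\|\omega\|$ and $\|h_j\omega\|\le C\rho_j\|\omega\|$. This proves (2) for $S=S_0$ and $h=\sum_jh_j$.

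\textbf{Step D: the limit $j\to\infty$.} We claim that $S_j\omega\to\omega$ as distributions for every smooth $\omega$. For a smooth function $f$, applying \eqref{Sbd} to $(f-f(x))\omega$ shows that $S_j(f\omega)-fS_j\omega\to0$ in $L^\infty$. As $S_j1=1$, the claim holds in degree $0$. If it holds for $\eta$, then
\begin{align*}
S_j(f\,d\eta)=f\,dS_j\eta+o(1)\longrightarrow f\,d\eta.
\end{align*}
Every smooth form of positive degree is a finite sum of forms $f\,d\eta$, so the claim follows by induction. Summing \eqref{step} over $j$ gives \eqref{hf} for smooth forms. By density, (3) holds on $W^{1,2}$.
\end{proof}

We record the consequences that we need.

\begin{lemma}\label{conseq}
There exist $c,C>0$ such that:
\begin{enumerate}
\item $\Vol(B_\rho(x))\ge c\rho^n$ for all $x\in M$ and $\rho\le1$;
\item for $\omega\in W^{1,2}$ and $S$ of scale $r\le r_1$,
\begin{align}\label{garding}
\|\omega\|^2\le|\langle S\omega,\omega\rangle|+Cr\|\omega\|\,\|D\omega\|;
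\end{align}
\item if $M$ has diameter at most $D_0$, every positive eigenvalue of $\Delta$ is at least $c(n,\Lambda,D_0)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), choose the separated set to contain $x$. Then Lemma \ref{homotopy} (1) gives $1\le Cr^{-n}\Vol(B_{Cr}(x))$ for all $r\le r_1$.

For (2), pair \eqref{hf} with $\omega$ and use $\langle dh\omega,\omega\rangle=\langle h\omega,d^*\omega\rangle$.

For (3), let the constants depend also on $D_0$. By the Hodge decomposition, a positive eigenvalue $\lambda$ has an exact eigenform $\omega=d\alpha$ in some degree. Take $r=r_1$. The complex $K(\phi)$ has bounded size, and $I\omega=\partial^*I\alpha$ is a coboundary. Hence $I\omega=\partial^*b$ with $\sup|b|\le C\sup|I\omega|\le C\|\omega\|$. By \eqref{hf}, $\omega=d\beta$ for $\beta=W_\phi b+h\omega$, and $\|\beta\|\le C\|\omega\|$. Thus
\begin{align*}
\|\omega\|^2=\langle\beta,d^*\omega\rangle\le C\sqrt\lambda\,\|\omega\|^2,
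\end{align*}
which proves (3).
\end{proof}

Let $s_k$ denote the $k^{\text{th}}$ singular value of an operator. For $x\in M$ and $R\ge1$, put $\zeta_R=\psi(d(x,\cdot)/R)$.

\begin{lemma}\label{singular}
Let $E$ be the spectral projection of $\Delta$ onto $[0,b]$. Then
\begin{enumerate}
\item $s_k\big(\zeta_R(D+\ii)^{-1}\big)\le C(n,\Lambda,R)\,k^{-1/n}$;
\item $s_k(\zeta_RE)\le C(n,\Lambda,R,b)\,k^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T=\zeta_R(D+\ii)^{-1}$. Then $\|T\|\le1$ and $\|DT\|\le C$. By Lemma \ref{homotopy} (1), $ST$ has rank at most $C(R)r^{-n}$. On its kernel, \eqref{garding} gives $\|T\eta\|\le Cr\|\eta\|$. As $r\le r_1$ is arbitrary, (1) follows.

For (2), since $\zeta_{2R}=1$ on the support of $\zeta_R$, we have
\begin{align*}
\zeta_RE=\zeta_{2R}(D+\ii)^{-1}\Big(\zeta_R\,(\zeta_{2R}E)\,(D+\ii)E+[D,\zeta_R]\,(\zeta_{2R}E)\Big).
\end{align*}
The operators $(D+\ii)E$ and $[D,\zeta_R]$ have norm at most $C(b)$. By (1) and the inequalities for the singular values of sums and products,
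\begin{align*}
s_{3k}(\zeta_RE)\le C(R,b)\,k^{-1/n}s_k(\zeta_{2R}E).
\end{align*}
Applying this $n$ times proves (2).
\end{proof}

\section{proof of Theorem \ref{thm3}}\label{sec4}

We work with pointed limits, because Section \ref{sec5} also needs the case $X=\R^n$. Throughout this section $M_i\in\cM(n,\Lambda)$ and $(M_i,x_i)\to(X,x)$. The sequence is noncollapsed by Lemma \ref{conseq} (1). We write $\zeta_i=\psi(d(x_i,\cdot)/R)$ and $\zeta=\psi(d(x,\cdot)/R)$, where $R\ge1$ is arbitrary.

A \emph{test form} on $X$ is a finite sum of forms $f_0\,df_1\wedge\cdots\wedge df_p$, where the $f_j$ are Lipschitz and $f_0$ has compact support. Test forms are dense in $L^2$. A \emph{test sequence} $\tau_i$ for a test form $\tau$ is obtained by replacing each $f_j$ with a sequence converging to it in energy, the supports of the $f_{0,i}$ being uniformly bounded. By Lemma \ref{functions}, every test form has a test sequence, and any two test sequences satisfy
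\begin{align}\label{gram}
\langle\tau_i,\tau_i'\rangle\to\langle\tau,\tau'\rangle.
\end{align}
The forms $d\tau_i$ are again a test sequence, as one sees by inserting a cutoff function in front. Their limit is the corresponding sum of the forms $df_0\wedge\cdots\wedge df_p$, which we denote by $d\tau$.

We write $\omega_i\wto\omega$ if $\|\omega_i\|$ is bounded and $\langle\omega_i,\tau_i\rangle\to\langle\omega,\tau\rangle$ for every test sequence. We write $\omega_i\to\omega$ if also $\|\omega_i\|\to\|\omega\|$. By \eqref{gram}, these are weak and strong convergence in varying Hilbert spaces in the sense of \cite[Section 2]{KS03}, and they have the usual properties. Bounded sequences have weakly convergent subsequences, the norm is weakly lower semicontinuous, the inner product of a strongly and a weakly convergent sequence converges, and every $L^2$ form on $X$ is a strong limit. Multiplication by $\zeta_i$ preserves weak convergence, since it preserves test sequences.

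The first lemma is where the Bochner formula for functions enters.

\begin{lemma}\label{dense}
There is a space $\mathcal E$ of test forms, dense in $L^2$, such that each $\eta\in\mathcal E$ has a test sequence with $\sup_i\|d^*\eta_i\|<\infty$.
\end{lemma}

\begin{proof}
Let $\mathcal E$ be spanned by the forms $f_0\,du_1\wedge\cdots\wedge du_p$, where $u_j=e^{-t\Delta}f_j$, $t>0$, and all the $f_j$ are Lipschitz with compact support. Letting $t\to0$ in Lemma \ref{functions} (3) shows that $\mathcal E$ is dense. The same lemma gives test sequences $\eta_i$ built from $u_{j,i}=e^{-t\Delta}f_{j,i}$. The integrated Bochner formula gives
\begin{align*}
\|\nabla^2u_{j,i}\|^2\le\|\Delta u_{j,i}\|^2+(n-1)\|du_{j,i}\|^2\le C(n,t)\|f_{j,i}\|^2.
\end{align*}
Since the $u_{j,i}$ are uniformly Lipschitz, $\|\nabla\eta_i\|$ is bounded, and so is $\|d^*\eta_i\|$.
\end{proof}

Passing to the limit in $\langle d\tau_i,\eta_i\rangle=\langle\tau_i,d^*\eta_i\rangle$, we get $|\langle d\tau,\eta\rangle|\le C(\eta)\|\tau\|$ for $\eta\in\mathcal E$. Hence $d\tau$ does not depend on the representation of $\tau$, and $d$ is closable on test forms. Its closure $d_X$ satisfies $d_X^2=0$. Therefore $D_X=d_X+d_X^*$ is self-adjoint, and $\Delta_X=D_X^2$ preserves degrees \cite{BL92}. If $X$ is a complete smooth manifold, these are the usual operators, because the minimal and maximal extensions of $d$ then agree.

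Pairing with test sequences also shows that
\begin{align}\label{adjoint}
\beta_i\wto\beta,\ \ \sup_i\|d^*\beta_i\|<\infty\quad\Longrightarrow\quad\beta\in\Dom(d_X^*),\ \ d^*\beta_i\wto d_X^*\beta.
\end{align}
The analogous statement for $d_X$, and the compactness, come from Lemma \ref{homotopy}.

\begin{lemma}\label{compact}
Let $\omega_i\in W^{1,2}$ satisfy $\omega_i\wto\omega$ and $\sup_i\|D\omega_i\|<\infty$. Then
\begin{enumerate}
\item $\zeta_i\omega_i\to\zeta\omega$ for every $R\ge1$;
\item $\omega\in\Dom(D_X)$ and $D\omega_i\wto D_X\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to prove that every subsequence has a further subsequence with these properties. Put $\alpha_i=\zeta_i\omega_i$ and $\alpha=\zeta\omega$. Then $\alpha_i\wto\alpha$ and $\|\alpha_i\|+\|D\alpha_i\|\le B$, with $B$ independent of $i$ and $R$.

Fix $r\le r_1$, and let $I,S,h$ be the operators of Lemma \ref{homotopy} at scale $r$ on $M_i$. The form $S\alpha_i$ involves only boundedly many points of the separated set, all at bounded distance from $x_i$. Along a subsequence these points converge, the part of the nerve that they span is constant, and the coefficients $I\alpha_i(\sigma)$ converge. The functions of the partition are smooth functions of the distances from these points, so they converge in energy by Lemma \ref{functions}. Thus there is a test form $\tau_r$ with
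\begin{align*}
S\alpha_i\to\tau_r,\qquad Sd\alpha_i=dS\alpha_i\to d\tau_r.
\end{align*}
By a diagonal argument this holds for a sequence $r\to0$. By Lemma \ref{homotopy} (2),
\begin{align}\label{graph}
\|\tau_r\|+\|d\tau_r\|\le CB.
\end{align}
For $\eta\in\mathcal E$, formula \eqref{hf} gives
\begin{align*}
|\langle\alpha_i-S\alpha_i,\eta_i\rangle|=|\langle h\alpha_i,d^*\eta_i\rangle+\langle hd\alpha_i,\eta_i\rangle|\le C(\eta)Br.
\end{align*}
Hence $\tau_r$ tends to $\alpha$ weakly in $L^2(X)$ as $r\to0$. By \eqref{garding},
\begin{align*}
\limsup_{i\to\infty}\|\alpha_i\|^2\le|\langle\tau_r,\alpha\rangle|+CB^2r.
\end{align*}
The right side tends to $\|\alpha\|^2$ as $r\to0$, which proves (1).

The graph of $d_X$ is weakly closed. So \eqref{graph} shows that $\zeta\omega\in\Dom(d_X)$ and $\|d_X(\zeta\omega)\|\le CB$. Letting $R\to\infty$, we get $\omega\in\Dom(d_X)$. For $\eta\in\mathcal E$ the forms $d^*\eta_i$ have uniformly bounded supports, so (1) and \eqref{adjoint} give
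\begin{align*}
\langle d\omega_i,\eta_i\rangle=\langle\omega_i,d^*\eta_i\rangle\longrightarrow\langle\omega,d_X^*\eta\rangle=\langle d_X\omega,\eta\rangle.
\end{align*}
Thus $d\omega_i\wto d_X\omega$. Applying \eqref{adjoint} to $\omega_i$ completes the proof of (2).
\end{proof}

For a bounded nonnegative operator $T$, let $\mu_k(T)$ be the supremum, over $k$-dimensional subspaces, of the minimum of its Rayleigh quotient. If $T$ is compact, this is its $k^{\text{th}}$ largest eigenvalue.

\begin{lemma}\label{spectral}
Let $G\ge0$ be a continuous function on $[0,\infty)$ which vanishes at infinity. Then, on $p$-forms,
\begin{align*}
\mu_k\big(\zeta_iG(\Delta)\zeta_i\big)\longrightarrow\mu_k\big(\zeta G(\Delta_X)\zeta\big)\quad\text{for every }k.
\end{align*}
\end{lemma}

\begin{proof}
Consider the functions $F\in C_0(\R)$ such that, along any subsequence, $\eta_i\wto\eta$ implies
\begin{align*}
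F(D)\eta_i\wto F(D_X)\eta\qquad\text{and}\qquad\zeta_iF(D)\eta_i\to\zeta F(D_X)\eta.
\end{align*}
They form a closed subalgebra. It contains $(t\pm\ii)^{-1}$: by Lemma \ref{compact}, any weak limit $\omega$ of $(D\pm\ii)^{-1}\eta_i$ solves $(D_X\pm\ii)\omega=\eta$, and the convergence is strong after multiplication by $\zeta_i$. By the Stone--Weierstrass theorem, the subalgebra is all of $C_0(\R)$.

Take $F(t)=G(t^2)$, and let $T_i$ and $T$ be the operators in the statement. Then $\eta_i\wto\eta$ implies $T_i\eta_i\to T\eta$. Approximating a basis of a $k$-dimensional subspace strongly, we get $\liminf\mu_k(T_i)\ge\mu_k(T)$. Conversely, suppose that $\mu_k(T_i)\to a>0$ along a subsequence. The first $k$ orthonormal eigenvectors of $T_i$ subconverge weakly, and hence strongly by the eigenvalue equation. Their limits are orthonormal eigenvectors of $T$ with eigenvalues at least $a$. Thus $\mu_k(T)\ge a$.
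\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
After rescaling, $M_i\in\cM(n,\Lambda)$. Choose $R$ larger than all the diameters, so that $\zeta_i=1$, and take $G(t)=(1+t)^{-1}$. By Lemma \ref{spectral} and Lemma \ref{singular} (1),
\begin{align*}
\mu_k\big((1+\Delta_X)^{-1}\big)=\lim_{i\to\infty}\big(1+\lambda_{p,k}(M_i)\big)^{-1}\le Ck^{-2/n}
\end{align*}
on $p$-forms. Hence $\Delta_X$ has compact resolvent and the eigenvalues converge. By Lemma \ref{conseq} (3), $\lambda_{p,k}(X)=0$ if and only if $\lambda_{p,k}(M_i)=0$ for all large $i$. This gives the last assertion.
\end{proof}

\section{proof of Theorem \ref{thm1} and Theorem \ref{thm2}}\label{sec5}

It remains to control the eigenvalues whose index tends to infinity along the sequence. We do this by applying Section \ref{sec4} at the scale of their wavelength.

\begin{lemma}\label{weyl}
Let $M_i\in\cM(n,\Lambda)$ converge to a compact space $X$. For every sequence $k_i\to\infty$,
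\begin{align}
\lim_{i\to\infty}\frac{k_i}{\lambda_{p,k_i}(M_i)^{n/2}}=w:=\binom np\frac{v_n\cH^n(X)}{(2\pi)^n}.
\end{align}
\end{lemma}

\begin{proof}
Let $\ell_i\to0$ be any positive sequence, and let $G\ge0$ be continuous with compact support in $[0,\infty)$. We claim that, on $p$-forms,
\begin{align}\label{trace}
\ell_i^n\,\Tr\,G(\ell_i^2\Delta)\longrightarrow\gamma\,\cH^n(X),\qquad\gamma:=\binom np(2\pi)^{-n}\int_{\R^n}G(|\xi|^2)\,d\xi.
\end{align}
Let $e_i(y)\ge0$ be the trace of the kernel of $G(\ell_i^2\Delta)$ at $(y,y)$. For $x,y\in M_i$ put
\begin{align*}
\zeta_x(y)=\psi\Big(\frac{d(x,y)}{\ell_i}\Big),\qquad m_i(y)=\ell_i^{-n}\int_{M_i}\zeta_x(y)^2\,dx,\qquad u_i(x)=\int_{M_i}\frac{\zeta_x(y)^2e_i(y)}{m_i(y)}\,dy.
\end{align*}
By Fubini's theorem, the left side of \eqref{trace} equals $\int_{M_i}u_i$.

For large $i$ the rescaled manifold $N_i=(M_i,\ell_i^{-2}g_i)$ belongs to $\cM(n,\Lambda)$. Lemma \ref{singular} (2) on $N_i$ gives
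\begin{align}\label{tail}
\mu_k\big(\zeta_xG(\ell_i^2\Delta)\zeta_x\big)\le Ck^{-2},
\end{align}
uniformly in $i$ and $x$. The trace of this operator is $\int\zeta_x^2e_i$, and $m_i\ge c$ by Lemma \ref{conseq} (1). Hence the functions $u_i$ are uniformly bounded.

Now let $x_i\to x$, where $x\in X$ is regular. By volume convergence and the Bishop--Gromov theorem, $\ell_i^{-n}\Vol(B_{R\ell_i}(x_i))\to v_nR^n$ for every $R$. So $(N_i,x_i)\to(\R^n,0)$ by Lemma \ref{volconv} (3). By Lemma \ref{spectral}, \eqref{tail} and dominated convergence, the traces converge to the Euclidean one:
\begin{align*}
\int_{M_i}\zeta_{x_i}^2e_i\longrightarrow\gamma\int_{\R^n}\psi(|y|)^2\,dy.
\end{align*}
By volume convergence for $N_i$, we also have $m_i\to\int_{\R^n}\psi(|y|)^2dy$ uniformly on the support of $\zeta_{x_i}$. Therefore $u_i(x_i)\to\gamma$.

It follows that, for any $\epsilon>0$, each regular point has a neighborhood in $Z$ on which $|u_i-\gamma|<\epsilon$ for all large $i$. Finitely many of these neighborhoods cover $X$ up to a set of measure less than $\epsilon$. For large $i$ they cover $M_i$ up to a set of volume less than $2\epsilon$. Since the $u_i$ are uniformly bounded, this proves \eqref{trace}.

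Approximating the characteristic function of $[0,1]$ from above and below by such functions $G$, we obtain
\begin{align*}
a_i^{-n/2}\,\#\{k:\lambda_{p,k}(M_i)\le a_i\}\longrightarrow w\quad\text{for every sequence }a_i\to\infty.
\end{align*}
Take $a_i^\pm=(1\pm\epsilon)(k_i/w)^{2/n}$. Then $a_i^-<\lambda_{p,k_i}(M_i)\le a_i^+$ for large $i$, which proves the lemma.
\end{proof}

We now prove the two main theorems in turn.

\begin{proof}[Proof of Theorem \ref{thm2}]
After rescaling we may work in $\cM(n,\Lambda)$. Suppose the theorem fails for some $\epsilon>0$. Then there are $M_i,M_i'\in\cM(n,\Lambda)$ of bounded diameter with $d_{\rm GH}(M_i,M_i')\to0$, a degree $p$ and indices $k_i$ for which \eqref{main} fails. By Gromov's precompactness theorem we may assume that both sequences converge to the same compact space $X$. We may also assume that $k_i$ is constant or tends to infinity.

If $k_i\to\infty$, then $\lambda_{p,k_i}(M_i')/\lambda_{p,k_i}(M_i)\to1$ by Lemma \ref{weyl}. If $k_i=k$, then both eigenvalues tend to $\lambda_{p,k}(X)$ by Theorem \ref{thm3}. When this limit is positive, their ratio tends to $1$. When it is zero, both eigenvalues vanish for large $i$ by Lemma \ref{conseq} (3). In every case \eqref{main} holds at the index $k_i$ for large $i$, a contradiction.
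\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
After rescaling we may assume that $M$ and $M'$ both have $\Ric\ge-(n-1)$. Let $\eta$ be as in Lemma \ref{perelman}, and let $V(\rho)$ be the volume of a ball of radius $\rho$ in hyperbolic $n$-space. Choose $\rho>0$ so small that
\begin{align*}
(n-1)\rho^2\le\eta,\qquad v_n\rho^n\ge(1-\eta/2)V(\rho),
\end{align*}
and every ball of radius $\rho$ in $M$ has volume at least $(1-\eta/4)v_n\rho^n$. By Lemma \ref{volconv}, if $\delta$ is small, every ball of radius $\rho$ in $M'$ has volume at least $(1-\eta/2)v_n\rho^n$. The Bishop--Gromov theorem then gives, on both manifolds,
\begin{align*}
\Vol(B_t(x))\ge\frac{V(t)}{V(\rho)}\Vol(B_\rho(x))\ge(1-\eta)v_nt^n\quad\text{for all }x\text{ and }t\le\rho.
\end{align*}
By Lemma \ref{perelman}, $M$ and $M'$ are $2$-contractible up to scale $\rho/16$. Their diameters are at most ${\rm diam}(M)+2\delta$. After decreasing $\delta$, Theorem \ref{thm2} gives \eqref{main}.
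\end{proof}

\end{document}
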